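\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{\mathsf{T}}
\DeclareMathOperator{\gw}{GW}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Improved Gaussian width bounds with applications to random differences and locally decodable codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the Gaussian width of the image of the $n$-dimensional cube under a map $\psi:\R^n\to\R^k$ whose coordinates are multilinear polynomials of degree~$d$ and multiplicity~$t$.
We show that it is $O_d(nt\sqrt{kn^{1-2/d}\log n})$ for every $d\ge2$, which answers a question of Bri\"et and Gopi.
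For every $d\geq 3$, we also show that it is $o(ntk)$ already when $k\ge\omega(n^{1-2/d}(\log n)^{1-\gamma_d})$, where $\gamma_d=1/d$ for odd~$d$ and $\gamma_d=2/(3d)$ for even~$d$.
This has the following consequences.
\begin{itemize}
\item Szemer\'edi's theorem for $d$-term progressions in $\Z/N\Z$ holds with random differences of density $\omega(N^{-2/d}(\log N)^{1-\gamma_d})$.
\item A binary $q$-query locally decodable code of length~$n$ encodes $O(n^{1-2/q}(\log n)^{1-\gamma_q})$ bits. For every $q\ge3$, this improves by a power of $\log n$ on the bounds of Kerenidis and de Wolf ($q$ even) and of Janzer and Manohar ($q$ odd).
\end{itemize}
We also determine, up to a factor $\sqrt{\log n}$, the type-2 constant of the space of $d$-linear forms on~$\ell_p^n$ when $p\ge2\lceil d/2\rceil$.
\end{abstract}
\maketitle

\section{Introduction}

For a bounded set $T\subseteq\R^k$ and a standard Gaussian vector $g\in\R^k$, the \emph{Gaussian width} of~$T$ is
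\[
\gw(T)=\E\sup_{x\in T}\langle x,g\rangle .
\]
Several problems in combinatorics and coding theory come down to estimating it when~$T$ is the image of a cube under a polynomial map in which no variable carries much weight.
Say that a multilinear polynomial $\sum_S c_S\prod_{v\in S}x_v$ has \emph{multiplicity} at most~$t$ if $\sum_{S\ni v}|c_S|\le t$ for every~$v$.
Bri\"et and Gopi~\cite{BG} proved that if the coordinates of $\psi:\R^n\to\R^k$ have 0-1 coefficients, degree at most~$d$ and multiplicity at most~$t$, then\footnote{We write $\lesssim$ for an inequality up to a constant factor, which may depend on any subscripts. Logarithms are natural and $n\ge2$ throughout.}
\begin{equation}\label{eq:BG}
\gw\big(\psi(\{0,1\}^n)\big)\lesssim_d nt\sqrt{kn^{1-1/\lceil d/2\rceil}\log n}.
\end{equation}
They asked whether the exponent can be replaced by $1-2/d$. Our first result shows that it can, even for real coefficients.

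\begin{theorem}\label{thm:main}
Let $d\ge2$ and suppose that the coordinates of $\psi:\R^n\to\R^k$ are multilinear polynomials of degree at most~$d$ and multiplicity at most~$t$. Then
\[
\gw\big(\psi([-1,1]^n)\big)\lesssim_d nt\sqrt{kn^{1-2/d}\log n}.
\]
\end{theorem}

The trivial bound is $ntk$, and in applications it matters most how large~$k$ must be for the width to fall below this.
Theorem~\ref{thm:main} requires $k$ to exceed $n^{1-2/d}\log n$.
When $d=2$ the logarithm is necessary, because of the Hadamard code.
Our second result shows that in every higher degree, even or odd, part of it can be removed. Put
\[
\gamma_d=\frac1d\quad\text{for odd $d$},\qquad \gamma_d=\frac2{3d}\quad\text{for even $d$}.
\]

\begin{theorem}\label{thm:log}
Let $d\ge3$ and let $\psi$ be as in Theorem~\ref{thm:main}. Then
\[
\gw\big(\psi([-1,1]^n)\big)\lesssim_d ntk\,\Big(\frac{n^{1-2/d}(\log n)^{1-\gamma_d}}{k}\Big)^{1/8}.
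\]
\end{theorem}

The closest earlier results are lower bounds for locally decodable codes with an odd number of queries.
The exponent $1-2/d$ was reached there by Alrabiah, Guruswami, Kothari and Manohar~\cite{AGKM} for $d=3$, and for all odd~$d$ by Janzer and Manohar~\cite{JM} and by Basu, Hsieh, Kothari and Lin~\cite{BHKL}.
In our terms, these works show that width $\beta ntk$ forces $k$ to be at most $n^{1-2/d}$ times powers of $1/\beta$ and $\log n$.
Theorem~\ref{thm:main} is the statement that $\beta^{-2}\log n$ suffices. The larger powers of $1/\beta$ obtained before lose a power of~$n$ in the width when, say, $k=n$.
Theorem~\ref{thm:log} is new already for constant~$\beta$. It is stronger than Theorem~\ref{thm:main} in the range $k\le n^{1-2/d}(\log n)^{1+\gamma_d/3}$.
We do not lower the exponent $1-2/d$ itself, which would give polynomially stronger bounds for codes, and we do not expect $\gamma_d$ to be optimal.

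Three applications follow.
We leave aside the application in~\cite{BG} to upper tails of progression counts, since that problem has since been solved in a much wider range by other methods~\cite{HMS}.

\subsection{Random differences in Szemer\'edi's theorem}
Call $D\subseteq\Z/N\Z$ \emph{$(d-1,\alpha)$-intersective} if every subset of $\Z/N\Z$ of density at least~$\alpha$ contains $d$ distinct elements $a,a+y,\dots,a+(d-1)y$ with $y\in D$.
Let $[\Z/N\Z]_p$ be the random set that includes each element independently with probability~$p$.
For even~$d$, this set is intersective with high probability when $p\ge\omega(N^{-2/d}\log N)$~\cite{BDG,BG}.
For odd~$d$, Bri\"et and Castro-Silva~\cite{BC} obtained the same exponent with a higher power of $\log N$.

\begin{theorem}\label{thm:diff}
Let $d\ge3$ and $\alpha\in(0,1)$. If $p\ge\omega(N^{-2/d}(\log N)^{1-\gamma_d})$, then $[\Z/N\Z]_p$ is $(d-1,\alpha)$-intersective with probability $1-o(1)$.
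\end{theorem}

Dahia~\cite{Dah} recently showed that in $\{1,\dots,N\}$, density $CN^{-c/\log\log d}$ suffices, which is much better for large~$d$.
Theorem~\ref{thm:diff} is therefore of interest for short progressions, such as $d=3$ and $d=4$.

\subsection{Locally decodable codes}
A map $C:\{-1,1\}^k\to\{-1,1\}^n$ is a \emph{$(q,\delta,\beta)$-locally decodable code} if for each $i\in[k]$ there is a randomized algorithm with the following property.
Given any word that differs from a codeword $C(b)$ in at most $\delta n$ places, it reads at most $q$ bits and returns $b_i$ with probability at least $\frac12+\beta$.
For fixed $\delta,\beta$ and even~$q$, Kerenidis and de Wolf~\cite{KdW} proved that $k\lesssim n^{1-2/q}\log n$.
For odd~$q$, Janzer and Manohar~\cite{JM} proved that $k\lesssim_q \beta^{-6-2/q}\delta^{-2-2/q}n^{1-2/q}\log n$.
To our knowledge these are the best bounds to date.

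\begin{theorem}\label{thm:ldc}
For $q\ge3$, every $(q,\delta,\beta)$-locally decodable code satisfies
\[
k\lesssim_q n^{1-2/q}\min\big\{(\beta\delta)^{-2}\log n,\ (\beta\delta)^{-8}(\log n)^{1-\gamma_q}\big\}.
\]
\end{theorem}

For fixed $\delta$ and $\beta$, the lower bound on the length thus rises from $k^3/\log^3k$ to $k^3/\log^2k$ for three queries, and from $k^2/\log^2k$ to $k^2/\log^{5/3}k$ for four.
The shortest known codes still have superpolynomial length~\cite{BPP}.

\subsection{Type constants}
Let $\mathcal L^n_{d,p}$ be the space of $d$-linear forms on $\ell_p^n$ with its usual (injective) norm.
Its type-2 constant $T_2(\mathcal L^n_{d,p})$ is the least~$T$ such that $\E\|\sum_i\eps_i\Lambda_i\|^2\le T^2\sum_i\|\Lambda_i\|^2$ for all forms $\Lambda_i$ and independent uniform signs~$\eps_i$.
Bandeira, Gopi, Jiang, Lucca and Rothvoss~\cite{BGJLR} showed that for $2\le p<\infty$ it lies between $n^{1/2-1/p}$ and $n^{1/2-1/\max\{p,2d\}}\log n$, up to constants, and Aden-Ali~\cite{Ade} removed the logarithm.
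The lower bound is conjectured to be correct up to logarithms \cite[Conjecture~16]{Open}.
We confirm this for $p\ge2\lceil d/2\rceil$, where previously $p\ge2d$ was needed, apart from the classical case $p=d=2$.

\begin{theorem}\label{thm:type}
For $d\ge2$, $2\le p<\infty$ and $p_0=\max\{p,2\lceil d/2\rceil\}$,
\[
T_2(\mathcal L^n_{d,p})\lesssim_{d,p}n^{1/2-1/p_0}\sqrt{\log n}.
\]
\end{theorem}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

From now on, implied constants may depend on~$d$, the vector $\eps$ is uniform in $\{-1,1\}^k$, and $\|\cdot\|$ is the Euclidean norm of a vector or array.
We first state the main tool and outline the argument.

Let $F$ be an $r$-linear form on $\R^{V_1}\times\dots\times\R^{V_r}$, and call its arguments \emph{blocks}.
For a point $z=(z_1,\dots,z_r)$ and $U\subseteq[r]$, let $\partial_UF(z)$ be the array of coefficients of the form that remains after substituting $z_j$ into each block $j\notin U$. In particular, $\partial_\emptyset F(z)=F(z)$.

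\begin{lemma}[Splitting lemma]\label{lem:split}
Let $F_1,\dots,F_k$ be $r$-linear forms as above, with $|V_j|\le M$ for some $M\ge2$.
Let $\ell\ge1$ and $w_1,\dots,w_r>0$, and let $\Omega$ be a compact set of points that satisfy $\|z_j\|^2\le\ell w_j$ for all~$j$.
For $L\subseteq[r]$, put
\[
\cV(L)=\max_{U\subseteq L}\ \max_{z\in\Omega}\ \Big(\prod_{j\in U}w_j\Big)\sum_{i=1}^k\|\partial_UF_i(z)\|^2 .
\]
Then for every partition $[r]=L\cup R$ and every $K\ge2$,
\[
\Big(\E\max_{z\in\Omega}\sum_{i=1}^k\eps_iF_i(z)\Big)^2\lesssim_r\frac{\ell\log M}{\log K}\big(\cV(L)+K\,\cV(R)\big).
\]
\end{lemma}

The proof is in Section~\ref{sec:split}.
We call $L$ and $R$ the two \emph{sides} and $w_j$ the \emph{weight} of block~$j$.
A block that ranges over $[-1,1]^n$ will always get weight $w=n/\ell$, and $K=2$ unless stated otherwise.

Estimates in terms of the arrays $\partial_UF_i$ go back to Lata\l a~\cite{Lat} and also appear in~\cite{BGJLR,Ade}.
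In Lemma~\ref{lem:split}, only sets~$U$ within one side occur.
The lemma replaces the combination of a Kikuchi-type matrix~\cite{WAM}, a pruning step and the matrix Khintchine inequality, and it has two advantages.
It needs no control over individual rows of a matrix, so the forms $F_i$ may have random coefficients that cancel.
Also, the logarithm disappears if $\cV(R)$ is polynomially smaller than $\cV(L)$.

For even~$d$, we simply put $d/2$ blocks on each side.
For odd~$d$, we follow the outline of~\cite{AGKM,JM}. Heavily used tuples of variables are split off as in~\cite{GKM}, with the thresholds of~\cite{JM}, and treated as single variables.
In the remaining part, Cauchy--Schwarz eliminates one block, and a random bipartition of $[k]$ restores independence.
The new point is that the resulting derivatives are bounded by suprema of the same kind as the one being estimated, instead of by counting monomials.
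This gives an inequality that bounds the supremum in terms of itself, with no loss in~$k$.

\medskip
We work with the following objects.
A \emph{system} is a finite set $H$ of \emph{edges}. Each edge $e$ has a color $\chi(e)\in[k]$, a sign $\sigma(e)$ and coordinates $e_1,\dots,e_d\in[n]$, and two edges of the same color differ in every coordinate.
Let $H_i$ be the set of edges of color~$i$, so that $|H_i|\le n$.
For $S\subseteq[d]$ and $x=(x_1,\dots,x_d)\in([-1,1]^n)^d$, write $e_S=(e_j)_{j\in S}$ and $x^e_S=\prod_{j\in S}x_j(e_j)$. Define
\[
T_i(x)=\sum_{e\in H_i}\sigma(e)x^e_{[d]},\qquad G=\sum_{i=1}^k\eps_iT_i,\qquad W(H)=\E\max_xG(x).
\]
Note that $0\le W(H)\le nk$ and that $W$ is subadditive under partitions of~$H$.

\begin{lemma}\label{lem:reduce}
Let $\alpha\in[\frac12,1]$ and $B>0$. Suppose that for every~$k$, all systems with $k$ colors and coordinates in $[2n]$ satisfy $W(H)\le Bk^\alpha$.
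Then every $\psi$ as in Theorem~\ref{thm:main} satisfies $\gw(\psi([-1,1]^n))\lesssim tBk^\alpha$.
\end{lemma}

\begin{proof}
Constant terms do not affect the width.
By approximation and scaling, we may assume that $t$ and all coefficients are integers.
Then $\psi_i$ is a sum of signed monomials, possibly repeated, and each of them shares a variable with at most $d(t-1)$ others.
Greedy coloring divides them into $dt$ families of pairwise disjoint monomials.
It therefore suffices to treat the case $t=1$.

To each monomial $\pm x_{v_1}\cdots x_{v_m}$ of $\psi_i$, assign an edge with color~$i$, the same sign, and coordinates $(v_1,\dots,v_m,n+v_1,\dots,n+v_1)$.
This is a system, and $\psi_i(x)=T_i(\tilde x,\dots,\tilde x)$ for $\tilde x=(x,1,\dots,1)\in[-1,1]^{2n}$.
Write $g_i=\eps_i\int_0^\infty 1_{|g_i|>u}\,du$ and let $k_u$ be the number of $i$ with $|g_i|>u$.
Conditioning on the $|g_i|$ and using concavity, the width is at most
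\[
\int_0^\infty B\,\E[k_u^\alpha]\,du\le Bk^\alpha\int_0^\infty\Pr[|g_1|>u]^\alpha\,du\lesssim Bk^\alpha.\qedhere
\]
\end{proof}

For nonempty $S\subseteq[d]$, an \emph{$S$-grouping} of $H$ is a partition $\cP$ of $H$ into classes on each of which $e_S$ is constant.
The edges in a class have distinct colors.
Let $\tau_i(x)\in[-1,1]^{\cP}$ have entry $\sigma(e)x^e_{[d]\setminus S}$ at the class of each $e\in H_i$ and zeros elsewhere, and put $Z_\cP=\max_x\|\sum_i\eps_i\tau_i(x)\|$.
By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
W(H)^2\le|\cP|\,\E Z_\cP^2 .
\end{equation}
If the classes are the fibers of $e\mapsto e_S$, we write $Z_S$ for $Z_\cP$. Thus $Z_S=\max_x\|\partial_SG(x)\|$.

To \emph{extract $S$-classes of size $D$} from a system, repeatedly remove $D$ edges with a common value of~$e_S$, for as long as possible.
The removed edges form a system that has an $S$-grouping with at most $nk/D$ classes, all of size~$D$.
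Among the remaining edges, fewer than $D$ share any value of~$e_S$.

We bound $Z_\cP$ in two ways.

\begin{lemma}\label{lem:direct}
Let $\cP$ be an $S$-grouping with at most $n^d$ classes, each of size at most~$D$.
Let $1\le w\le n$ and $\ell=n/w$, and let $a,b\ge0$ be integers with $a+b=d-|S|$ and $w^a,w^b\le n$.
Then for all $K\ge2$,
\[
\E Z_\cP^2\lesssim\frac{\log n}{\log K}\big(w^ank+K\ell nD\big).
\]
\end{lemma}

\begin{proof}
Let $F_i(y,x)=\langle y,\tau_i(x)\rangle$, where $y$ ranges over the Euclidean unit ball of $\R^\cP$, so that $Z_\cP=\max_{y,x}\sum_i\eps_iF_i(y,x)$.
Give $y$ weight $1/\ell$. Put $y$ and $a$ of the other blocks in~$L$, and the remaining $b$ blocks in~$R$.

The monomials of $F_i$ correspond to the edges of $H_i$ and have no variables in common.
Write $y_e$ for the entry of $y$ at the class of~$e$, so that $\sum_{e\in H}y_e^2\le D$.
Then $\sum_i\|\partial_UF_i\|^2$ is at most $nk$ if $U$ contains the block~$y$, at most $D$ if $U$ is nonempty and does not contain it, and at most $nD$ if $U$ is empty.
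Hence $\cV(L)\le w^ank/\ell+nD$ and $\cV(R)\le nD$, and Lemma~\ref{lem:split} bounds $(\E Z_\cP)^2$ as required.
Finally, $Z_\cP$ is a seminorm of~$\eps$, so $\E Z_\cP^2\lesssim(\E Z_\cP)^2$ by Kahane's inequality \cite[Theorem~4.7]{LT}.
\end{proof}

\begin{lemma}\label{lem:square}
For every grouping $\cP$ there is a set $I\subseteq[k]$ such that
\[
\E Z_\cP^2\le nk+4\,\E\max_{x,x'}\sum_{i\in I}\eps_iF_i(x,x'),
\quad\text{where}\quad
F_i(x,x')=\Big\langle\tau_i(x),\sum_{j\notin I}\eps_j\tau_j(x')\Big\rangle .
\]
\end{lemma}

\begin{proof}
Expand $\|\sum_i\eps_i\tau_i(x)\|^2$. The diagonal terms add up to at most $nk$.
The other terms add up to four times the average of $\sum_{i\in I}\eps_iF_i(x,x)$ over a uniformly random $I\subseteq[k]$.
Move this average outside the maximum over~$x$ and fix the best~$I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $w=n^{2/d}$ and $\ell=n/w$. By Lemma~\ref{lem:reduce}, it suffices to show that every system satisfies
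\begin{equation}\label{eq:W}
W(H)^2\lesssim n^2k\ell\log n.
\end{equation}
This is trivial if $k<\ell$, so assume that $k\ge\ell$.
We have $|T_i|\le n$, and $\|\partial_UT_i\|^2\le n$ for nonempty~$U$.
If $d$ is even, then $w^{d/2}=n$, and \eqref{eq:W} follows from Lemma~\ref{lem:split} with $d/2$ blocks on each side.

Now let $d=2h+1$.
For each $S\subseteq[d]$ of size $m\in\{2,\dots,h+1\}$ in turn, extract $S$-classes of size $D_m=\lceil kw^{h+1-m}/\ell\rceil$.
Lemma~\ref{lem:direct}, with $a=h+1-m$ and $b=h$, shows that any $S$-grouping with at most $n^d$ classes of size at most $D_m$ satisfies
\begin{equation}\label{eq:ZS}
\E Z_\cP^2\lesssim nk\,w^{h+1-|S|}\log n.
\end{equation}
Each extracted system has at most $nk/D_m\le n\ell$ classes, so it obeys~\eqref{eq:W} by \eqref{eq:CS} and~\eqref{eq:ZS}.
There are $O(1)$ of them. We may therefore assume that $H$ consists of the remaining edges, in which case \eqref{eq:ZS} holds for $Z_S$ whenever $2\le|S|\le h+1$.

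Let $X=\max_j\E Z_{\{j\}}^2$, and relabel the coordinates so that the maximum is attained at $j=d$.
Put $Y=nk\ell\log n$. By~\eqref{eq:CS}, it is enough to show that $X\lesssim Y$.
Apply Lemma~\ref{lem:square} to the fibers of $e\mapsto e_d$. With $G'=\sum_{j\notin I}\eps_jT_j$, the resulting forms are
\[
F_i(x,x')=\langle\partial_{\{d\}}T_i(x),\partial_{\{d\}}G'(x')\rangle .
\]
Define $Z'_S$ as $Z_S$, with $G'$ in place of~$G$. Jensen's inequality gives $\E (Z_S')^2\le\E Z_S^2$.

Condition on $(\eps_j)_{j\notin I}$.
The forms $F_i$ have $4h$ blocks. Let $L$ consist of $x_1,\dots,x_h$ and $x_1',\dots,x_h'$, and let $R$ consist of the others.
Consider a subset $U$ of one side, made up of the blocks $x_j$ for $j\in A$ and $x_j'$ for $j\in B$, where $|A|,|B|\le h$. We claim that
\[
\|\partial_UF_i\|\le
\begin{cases}
Z'_{B\cup\{d\}}&\text{if $A\ne\emptyset$},\\
Z'_B&\text{if $A=\emptyset$ and $B\neq\emptyset$},\\
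\sqrt n\,Z'_{\{d\}}&\text{if $A=B=\emptyset$}.
\end{cases}
\]
In the first case, the entry of $\partial_UF_i$ at $(u,v)\in[n]^A\times[n]^B$ vanishes unless $u=e_A$ for an edge $e\in H_i$, which is then unique.
That entry is at most $|\partial_{B\cup\{d\}}G'(x')(v,e_d)|$ in absolute value, and distinct edges of $H_i$ have distinct~$e_d$.
In the second case, $\partial_UF_i$ equals $\partial_BG'$ evaluated at the point $(x_1',\dots,x_{2h}',\partial_{\{d\}}T_i(x))$, which lies in the cube.
The third case is Cauchy--Schwarz.

Multiply the square of each bound by $w^{|U|}$ and take expectations.
If $B=\emptyset$, or if $A=\emptyset$ and $|B|=1$, the result is at most $nX$, because $w^h\le n$.
In all other cases \eqref{eq:ZS} applies, and the result is $\lesssim w^{2h}nk\log n=nY$.
Thus $\E[\cV(L)+\cV(R)]\lesssim kn(X+Y)$. Lemmas~\ref{lem:square} and~\ref{lem:split} and Jensen's inequality now give
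\[
X\lesssim nk+\sqrt{\ell\log n\cdot kn(X+Y)}\lesssim Y+\sqrt{Y(X+Y)},
\]
which implies that $X\lesssim Y$.
\end{proof}

\section{Proof of Theorem~\ref{thm:log}}\label{sec:log}

The plan is to take $\ell$ smaller than $n^{1-2/d}$ by a power of $\log n$ and to make up for this by substitutions that multiply the number of monomials.
A substitution replaces a variable by the sum of the monomials it is multiplied with in~$G$, as in Lemma~\ref{lem:square}.
One substitution suffices for odd~$d$, and two are needed for even~$d$.
This can only work if sets of more than $d/2$ coordinates are shared by very few edges, which we arrange by using Lemma~\ref{lem:direct} with a large~$K$.
Squaring over classes of equal size is an idea from~\cite{BHKL}, and repeated substitution was used for locally correctable codes in~\cite{KM}.

Let $d\ge3$ and set
\[
h=\lfloor d/2\rfloor,\qquad\lambda=(\log n)^{\gamma_d},\qquad w=n^{2/d}\lambda,\qquad\ell=n/w,\qquad\kappa=\frac{k}{\ell\log n}.
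\]
By Lemma~\ref{lem:reduce} with $\alpha=7/8$, it suffices to prove that every system satisfies
\begin{equation}\label{eq:goal}
W(H)\lesssim nk\,\kappa^{-1/8}.
\end{equation}
This is trivial for bounded~$\kappa$. If $\kappa\ge\log n$, then \eqref{eq:W} gives $W(H)\lesssim nk\sqrt{\lambda/\kappa}\lesssim nk\kappa^{-1/3}$.
We may thus assume that $1\le\kappa\le\log n$ and that $n$ is large.
With $\eta=1/(4d)$, we then have $\kappa\le k\le n$ and
\begin{equation}\label{eq:params}
\lambda^d\le n^{\eta},\qquad w^m\le n^{1-2\eta}\ \text{ for integers $m<d/2$},\qquad w^{d-1}\kappa=nk\,\frac{\lambda^d}{\log n}\le nk.
\end{equation}
Define thresholds $D_m=kw^{1-m}$ for $1\le m<d/2$, and $D_h=k/\ell=\lambda^hkw^{1-h}$ if $d=2h$.
All of them are at least~$\kappa$.
Let $\Delta_j$ denote the largest number of edges of a system that agree on some set of $j$ coordinates. We always have $\Delta_1\le k=D_1$.

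In this section we use Lemma~\ref{lem:split} through a counting criterion.
Consider a multilinear form whose blocks range over $[-1,1]^n$ and are divided into two sides.
Call it \emph{$\nu$-spread} if it is a sum of at most $\nu$ signed monomials (repetitions allowed) and the following holds.
For each nonempty subset $U$ of one side and each choice of one variable from every block in~$U$, the number $\mu$ of monomials containing all the chosen variables satisfies $w^{|U|}\mu\le\nu$.
Such a form has $w^{|U|}\|\partial_UF\|^2\le\nu^2$ on the cube for every subset $U$ of one side.
So if the forms $F_i$, $i\in I$, are $\nu$-spread with respect to the same sides, then
\begin{equation}\label{eq:spread}
\E\max\sum_{i\in I}\eps_iF_i\lesssim\sqrt{\ell\log n\cdot k\nu^2}=k\nu\,\kappa^{-1/2}.
\end{equation}

\begin{proposition}[One substitution]\label{prop:one}
Let $\theta\ge1$ and $1\le m\le h$, where $m\ge2$ if $d$ is even.
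Suppose that $H$ has an $S$-grouping with $|S|=m$ into at most $nk/D$ classes of size at most~$D$, where $D\ge\theta D_m$. Suppose also that
\begin{equation}\label{eq:codeg}
\Delta_j\le\theta D_j\ \ (j<m),\qquad\Delta_j\le n^\eta\theta D_j\ \ (j\le h),\qquad\Delta_j\le\kappa\ \ (j>h).
\end{equation}
Then $W(H)\lesssim nk\,\kappa^{-1/4}$.
\end{proposition}

\begin{proof}
Take the forms $F_i$ from Lemma~\ref{lem:square} and condition on $(\eps_j)_{j\notin I}$.
The monomials of $F_i$ correspond to pairs $(e,e')$ in a common class with $e\in H_i$ and $\chi(e')\notin I$. There are at most $nD$ such pairs.

Partition $[d]\setminus S$ into sets $J_1,J_2$ whose sizes differ by at most one. By the assumption on~$m$, both sizes are less than $d/2$.
Let one side consist of the blocks $x_j$ for $j\in J_1$ and $x_j'$ for $j\in J_2$, and the other side of the rest.
We check that $F_i$ is $nD$-spread.
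Prescribe $a$ coordinates of $e$ and $b$ coordinates of $e'$ within one side, so that $a,b<d/2$ and $a+b\le d-m$.

Suppose first that $a=0$ and $b\ge1$. Since $e'$ determines~$e$, we have $\mu\le\Delta_b$.
If $m<d/2$, then $w^b\mu\le n^\eta\theta kw=n^\eta w^m\theta D_m\le nD$.
If $m=d/2$, then $b<m$, and so $w^b\mu\le\theta kw=n\theta D_m\le nD$.

If $a\ge1$, then $e$ is determined, and we count the choices for~$e'$.
\begin{itemize}
\item If $b=0$, then $w^a\mu\le w^aD\le nD$.
\item If $b\ge1$ and $m+b\le h$, then $\mu\le n^\eta\theta D_{m+b}\le n^{2\eta}w^{-b}D$, so $w^{a+b}\mu\le nD$.
\item If $m+b>h$, then $w^{a+b}\mu\le w^{d-m}\kappa\le nkw^{1-m}\le nD$ by~\eqref{eq:params}.
\end{itemize}
Now \eqref{eq:CS}, Lemma~\ref{lem:square} and \eqref{eq:spread} give
\[
W(H)^2\lesssim\frac{nk}D\big(nk+knD\kappa^{-1/2}\big)\lesssim(nk)^2\kappa^{-1/2},
\]
where we used that $D\ge\kappa$.
\end{proof}

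\begin{proposition}[Two substitutions]\label{prop:two}
Let $d=2h\ge4$. If $\Delta_j\le D_j$ for $j\le h$ and $\Delta_{h+1}\le\kappa$, then $W(H)\lesssim nk\,\kappa^{-1/8}$.
\end{proposition}

\begin{proof}
Let $M_i=M_i(x)$ be the matrix of the bilinear form $T_i(x_1,\dots,x_{d-2},\cdot,\cdot)$, and let $M=\sum_i\eps_iM_i$.
Each row and column of $M_i$ has at most one nonzero entry, which lies in $[-1,1]$.
Given~$x$, put $z=x_d$ and $y=Mz/k$, both of which lie in $[-1,1]^n$.
Applying Cauchy--Schwarz twice,
\[
G(x)^4\le n^2\|Mz\|^4\le n^3\|M^\tp Mz\|^2=n^3k\,\langle y,MM^\tp Mz\rangle .
\]
The last inner product is the sum of the terms $\eps_j\eps_i\eps_l\langle y,M_jM_i^\tp M_lz\rangle$, each at most $n$ in absolute value.
The terms with a repeated index therefore contribute $O(nk^2)$.
For distinct $i,j,l$, a uniformly random $I\subseteq[k]$ contains $i$ and neither of $j,l$ with probability~$1/8$.
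As in Lemma~\ref{lem:square}, and restoring the terms with $j=l$ at a further cost of $O(nk^2)$, we find a set $I$ such that
\begin{equation}\label{eq:four}
W(H)^4\lesssim n^3k\Big(nk^2+\E\max\sum_{i\in I}\eps_iF_i\Big),\qquad
F_i=\big\langle y,M'(x')M_i(x)^\tp M'(x'')z\big\rangle .
\end{equation}
Here $M'=\sum_{j\notin I}\eps_jM_j$, and in the maximum all blocks of $x,x',x'',y,z$ range independently over $[-1,1]^n$.

Condition on $(\eps_j)_{j\notin I}$.
The monomials of $F_i$ correspond to triples $(e,e',e'')$ with $e\in H_i$, $e'_d=e_d$, $e''_{d-1}=e_{d-1}$ and $\chi(e'),\chi(e'')\notin I$. There are at most $nk^2$ of them.
The blocks of $F_i$ record the $2h-2$ unshared coordinates of $e$ and the $2h-1$ unshared coordinates of each of $e'$ and~$e''$.
Put $h-1$, $h$ and $h-1$ of these, respectively, on the first side. The second side then gets $h-1$, $h-1$ and~$h$.

We check that $F_i$ is $nk^2$-spread. By symmetry it suffices to consider the first side.
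Prescribe $a\le h-1$ coordinates of~$e$, $b\le h$ of~$e'$ and $c\le h-1$ of~$e''$.
We use \eqref{eq:params} and the bound $w^{j-1}\Delta_j\le\lambda^hk$ for $j\le h$.
\begin{itemize}
\item If $a\ge1$, then $e$ is determined and $\mu\le\Delta_{b+1}\Delta_{c+1}$. For $b<h$, this gives $w^{a+b+c}\mu\le w^a\lambda^dk^2\le nk^2$. For $b=h$, the choice of $\gamma_d$ gives
\[
w^{a+b+c}\mu\le w^{d-1}\kappa\cdot\lambda^hk=nk^2\,\frac{\lambda^{3h}}{\log n}=nk^2 .
\]
\item If $a=0$ and $b\ge1$, choose $e'$ first, which determines~$e$. Then $\mu\le\Delta_b\Delta_{c+1}$ and $w^{b+c}\mu\le w\lambda^dk^2\le nk^2$.
\item If $a=b=0$ and $c\ge1$, then likewise $\mu\le\Delta_c\,k$ and $w^c\mu\le w\lambda^hk^2\le nk^2$.
\end{itemize}
By \eqref{eq:spread} and \eqref{eq:four}, $W(H)^4\lesssim(nk)^4(k^{-1}+\kappa^{-1/2})$, and the claim follows as $k\ge\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
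We partition $H$ into $O(1)$ systems, each of which satisfies~\eqref{eq:goal}.

First, for each $S$ of size $h+1$, extract $S$-classes of size $D=\lceil\kappa\rceil$.
Each extracted system has at most $nk\le n^2$ classes.
Apply Lemma~\ref{lem:direct} to it, with $w_0=n^{2/(d-1)}$ and $\ell_0=n/w_0$ in place of $w$ and~$\ell$, and with
\[
a=0,\qquad b=d-h-1\le\frac{d-1}2,\qquad K=\frac k{\ell_0D}\ge\frac12\,n^{2/(d-1)-2/d}.
\]
Since $\log K\gtrsim\log n$, we get $\E Z_\cP^2\lesssim nk$. By~\eqref{eq:CS}, the extracted system has $W\lesssim nk\kappa^{-1/2}$.
The remaining edges satisfy $\Delta_j\le\kappa$ for all $j>h$.

Next, let $\theta$ run through $n,n^{1-\eta},n^{1-2\eta},\dots,1$.
For each~$\theta$, go through $m=2,\dots,h$ in increasing order, and for each $S$ of size $m$ extract $S$-classes of size $\lceil\theta D_m\rceil$.
Every system extracted in this way satisfies~\eqref{eq:codeg}.
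Indeed, the first condition is ensured by the earlier extractions with the same~$\theta$.
The second is ensured by those with the previous~$\theta$, or by $\Delta_j\le k\le n$ if $\theta=n$.
So Proposition~\ref{prop:one} applies to each of these systems.

The edges left at the end satisfy $\Delta_j\le D_j$ for $j\le h$.
If $d$ is even, apply Proposition~\ref{prop:two}.
If $d$ is odd, apply Proposition~\ref{prop:one} with $m=\theta=1$ and $D=k$ to the fibers of $e\mapsto e_d$.
\end{proof}

\section{Proof of the splitting lemma}\label{sec:split}

As in~\cite{KdW,BG}, we encode a point by a tensor power and express each $F_i$ as a quadratic form in the encoding.
The matrices we use are finite-dimensional versions of creation and annihilation operators.
They are combined with the following inequality, which is proved in Section~\ref{sec:entropy}.

\begin{lemma}[Entropy inequality]\label{lem:entropy}
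Let $A_1,\dots,A_k\in\R^{N\times N}$ and let $\Psi\in\R^N$ be a unit vector that depends on~$\eps$. Then for every $K>1$,
\[
\Big(\E\sum_{i=1}^k\eps_i\langle\Psi,A_i\Psi\rangle\Big)^2\le\frac{4\log N}{\log K}\;\E\sum_{i=1}^k\big(\|A_i\Psi\|^2+K\|A_i^\tp\Psi\|^2\big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Rounding up, we may assume that $\ell$ is an integer.
Consider a single block and drop its index, so that $z\in\R^V$ and $\|z\|^2\le\ell w$.
Take a space with orthonormal basis $u_0$, $u_*$ and $(u_v)_{v\in V}$, and define the unit vectors
\[
\phi=\frac1{\sqrt2}\Big(u_0+\sum_{v\in V}\frac{z(v)}{\sqrt{\ell w}}\,u_v+\sqrt{1-\frac{\|z\|^2}{\ell w}}\;u_*\Big),\qquad\Phi=\phi^{\otimes\ell}.
\]
Let $a_v$ be $2\sqrt{w/\ell}$ times the sum, over $s\in[\ell]$, of the matrix $u_0u_v^\tp$ acting on the $s$th tensor factor.
This matrix does not depend on~$z$.
If $\Phi^{s,v}$ denotes $\Phi$ with its $s$th factor replaced by~$u_v$, then
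\[
a_v\Phi=\frac{\sqrt2\,z(v)}{\ell}\sum_s\Phi^{s,0},\qquad a_v^\tp\Phi=\sqrt{\frac{2w}\ell}\,\sum_s\Phi^{s,v}.
\]
Taking inner products gives $\langle\Phi,a_v\Phi\rangle=z(v)$, as well as the Gram matrices
\begin{align*}
\big(\langle a_v\Phi,a_{v'}\Phi\rangle\big)_{v,v'}&=(1+1/\ell)\,zz^\tp\preceq2zz^\tp,\\
\big(\langle a_v^\tp\Phi,a_{v'}^\tp\Phi\rangle\big)_{v,v'}&=(1-1/\ell)\,zz^\tp+2w\,\mathrm{Id}\preceq2(zz^\tp+w\,\mathrm{Id}).
\end{align*}

Do this for every block and let $\Psi(z)=\Phi_1\otimes\dots\otimes\Phi_r$. This is a unit vector in dimension $N\le(M+2)^{r\ell}$.
Identify $F_i$ with its array of coefficients and put
\[
A_i=\sum_{v\in V_1\times\dots\times V_r}F_i(v)\bigotimes_{j\in L}a_{v_j}^\tp\otimes\bigotimes_{j\in R}a_{v_j},
\]
where the $j$th factor acts on~$\Phi_j$. Then $\langle\Psi(z),A_i\Psi(z)\rangle=F_i(z)$.
Tensor products of positive semidefinite matrices respect the order~$\preceq$, so
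\[
\|A_i\Psi(z)\|^2\le2^r\Big\langle F_i,\Big(\bigotimes_{j\in L}(z_jz_j^\tp+w_j\mathrm{Id})\otimes\bigotimes_{j\in R}z_jz_j^\tp\Big)F_i\Big\rangle
=2^r\sum_{U\subseteq L}\Big(\prod_{j\in U}w_j\Big)\|\partial_UF_i(z)\|^2 .
\]
Hence $\sum_i\|A_i\Psi(z)\|^2\le4^r\cV(L)$. In the same way, $\sum_i\|A_i^\tp\Psi(z)\|^2\le4^r\cV(R)$.
Apply Lemma~\ref{lem:entropy} to $\Psi(z)$, where $z=z(\eps)$ maximizes $\sum_i\eps_iF_i$ over~$\Omega$.
\end{proof}

\section{Proof of the entropy inequality}\label{sec:entropy}

For constant~$K$, Lemma~\ref{lem:entropy} is a form of the non-commutative Khintchine inequality~\cite{LP}.
We prove it by revealing the signs one at a time and tracking the von Neumann entropy, as in Nayak's bound for random access codes~\cite{Nay}.
The factor $\log K$ is gained by using the Hessian of the entropy, known as the Kubo--Mori metric.

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
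For a positive definite matrix $\rho$ and a symmetric matrix $\Xi$, let $f(\rho)=\Tr(\rho\log\rho)$ and
\[
Q_\rho(\Xi)=\int_0^\infty\Tr\big[(\rho+u\,\mathrm{Id})^{-1}\Xi(\rho+u\,\mathrm{Id})^{-1}\Xi\big]\,du=\sum_{a,b}\frac{\Xi_{ab}^2}{\Lambda(\rho_a,\rho_b)}.
\]
In the last expression, $\Xi$ is written in an orthonormal eigenbasis of~$\rho$, the $\rho_a$ are the eigenvalues, and $\Lambda(\alpha,\beta)=\int_0^1\alpha^s\beta^{1-s}\,ds$ is the logarithmic mean.
The standard integral formula for the derivative of the matrix logarithm gives $\frac{d^2}{ds^2}f(\rho+s\Xi)=Q_{\rho+s\Xi}(\Xi)$.

Suppose that $\rho\pm\Xi$ are positive definite. Then $\rho+s\Xi\preceq2\rho$ for $|s|\le1$.
Inversion reverses the order~$\preceq$, and $\Tr(X\Xi X\Xi)$ is increasing in $X\succeq0$. Therefore $Q_{\rho+s\Xi}(\Xi)\ge Q_{2\rho}(\Xi)=\frac12Q_\rho(\Xi)$.
Integrating twice,
\begin{equation}\label{eq:convex}
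\tfrac12\big(f(\rho+\Xi)+f(\rho-\Xi)\big)-f(\rho)\ge\tfrac14Q_\rho(\Xi).
\end{equation}
We also have
\[
\Lambda(\alpha,\beta)=\int_0^1\alpha^s(K\beta)^{1-s}K^{s-1}\,ds\le\frac{\alpha+K\beta}{\log K}.
\]
So by Cauchy--Schwarz in the eigenbasis of~$\rho$, every matrix $A$ satisfies
\begin{equation}\label{eq:dual}
\big(\Tr(\Xi A)\big)^2\le Q_\rho(\Xi)\cdot\frac{\Tr(\rho A^\tp A)+K\Tr(\rho AA^\tp)}{\log K}.
\end{equation}

Now fix $\delta\in(0,1)$ and let $P=(1-\delta)\Psi\Psi^\tp+\delta\,\mathrm{Id}/N$.
Put $P_i=\E[P\mid\eps_1,\dots,\eps_i]$.
Then $P_i=P_{i-1}+\eps_i\Xi_i$, where $\Xi_i$ depends only on $\eps_1,\dots,\eps_{i-1}$, and $\E[\eps_i\Tr(PA_i)]=\E\Tr(\Xi_iA_i)$.
Each $P_i$ is positive definite with trace one, so $-\log N\le f(P_i)\le0$.
By~\eqref{eq:convex} and telescoping, $\sum_i\E\,Q_{P_{i-1}}(\Xi_i)\le4\log N$.
Apply \eqref{eq:dual} with $\rho=P_{i-1}$, and then Cauchy--Schwarz over $i$ and~$\eps$. Since $\E P_{i-1}=\E P$, this gives
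\[
\Big(\E\sum_i\eps_i\Tr(PA_i)\Big)^2\le\frac{4\log N}{\log K}\;\E\sum_i\big(\Tr(PA_i^\tp A_i)+K\Tr(PA_iA_i^\tp)\big).
\]
Letting $\delta\to0$ proves the lemma.
\end{proof}

\section{Random differences in Szemer\'edi's theorem}

We deduce Theorem~\ref{thm:diff} by symmetrization, as in~\cite{BG}.
Let $Y$ be the set of $y\in\Z/N\Z$ for which $0,y,\dots,(d-1)y$ are distinct; it omits at most $d^2$ elements.
For $A\subseteq\Z/N\Z$, let $t_y(A)$ be the number of $a$ such that $a,a+y,\dots,a+(d-1)y\in A$.
By Varnavides' form of Szemer\'edi's theorem~\cite{Var}, there is a $c=c(d,\alpha)>0$ such that for large~$N$, every $A$ of density at least $\alpha$ has $\sum_{y\in Y}t_y(A)\ge cN^2$.

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
Let $D=[\Z/N\Z]_p$ and
\[
X=\max_{A\subseteq\Z/N\Z}\ \sum_{y\in Y}\big(p-1_D(y)\big)t_y(A)\ge0 .
\]
If $D$ is not $(d-1,\alpha)$-intersective, then $X\ge cpN^2$.
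Symmetrization gives
\[
\E X\le2\,\E\max_A\sum_{y\in D\cap Y}\eps_yt_y(A).
\]
For fixed~$D$, the progressions with difference in $D\cap Y$, colored by their difference, form a system with $n=N$.
By~\eqref{eq:goal} and Jensen's inequality,
\[
\E X\lesssim N(pN)^{7/8}\big(N^{1-2/d}(\log N)^{1-\gamma_d}\big)^{1/8}=o(pN^2).
\]
The result follows from Markov's inequality.
\end{proof}

\section{Locally decodable codes}

The reduction below is the smoothing argument of Katz and Trevisan~\cite{KT}, applied to polynomials.

\begin{proof}[Proof of Theorem~\ref{thm:ldc}]
Let $f_i(y)$ be the expected output of the $i$th decoder on the word $y\in\{-1,1\}^n$.
It is an average of decision trees of depth at most~$q$.
Hence it is a multilinear polynomial of degree at most~$q$ whose coefficients have absolute values summing to at most~$2^q$.
Put $t=q2^q/(\delta n)$, and call a variable heavy if the monomials containing it have total absolute coefficient greater than~$t$.
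Fewer than $\delta n$ variables are heavy.

Let $\psi_i$ be obtained from $f_i$ by setting its heavy variables to~$1$. Then $\psi_i$ has multiplicity at most~$t$.
Moreover, $\psi_i(C(b))$ is the value of $f_i$ on a word within distance $\delta n$ of $C(b)$, so $b_i\psi_i(C(b))\ge2\beta$ for all~$b$.
Choosing $b_i$ to be the sign of $g_i$ shows that $\gw(\psi([-1,1]^n))\gtrsim\beta k$.
As $nt\lesssim_q1/\delta$, the two bounds follow from Theorems~\ref{thm:main} and~\ref{thm:log}.
\end{proof}

\section{Proof of Theorem~\ref{thm:type}}

We use the following case of the multilinear Hardy--Littlewood inequality, due to Praciano-Pereira~\cite{Pra}.
If $p\ge2m$, then the coefficient array of any $m$-linear form $\Lambda$ on $\ell_p^n$ has Euclidean norm $\lesssim_{m,p}\|\Lambda\|_{\mathcal L^n_{m,p}}$.

Let $\Lambda_1,\dots,\Lambda_k\in\mathcal L^n_{d,p}$ and let $\Omega$ be the product of $d$ unit balls of $\ell_p^n$.
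Put $\ell=n^{1-2/p_0}$ and give every block the weight $w=n^{2/p_0-2/p}$.
By H\"older's inequality, $\|z_j\|^2\le n^{1-2/p}=\ell w$ on~$\Omega$.
Let $z\in\Omega$ and $|U|=m\le\lceil d/2\rceil$.
The $m$-linear form $\partial_U\Lambda_i(z)$ has norm at most $\|\Lambda_i\|_{\mathcal L^n_{d,p}}$ on $\ell_p^n$, and therefore at most $w^{-m/2}\|\Lambda_i\|_{\mathcal L^n_{d,p}}$ on $\ell_{p_0}^n$.
Since $p_0\ge2m$, it follows that
\[
w^m\|\partial_U\Lambda_i(z)\|^2\lesssim_{d,p}\|\Lambda_i\|_{\mathcal L^n_{d,p}}^2 .
\]
Lemma~\ref{lem:split}, with sides of sizes $\lceil d/2\rceil$ and $\lfloor d/2\rfloor$, and Kahane's inequality now give
\[
\E\Big\|\sum_i\eps_i\Lambda_i\Big\|_{\mathcal L^n_{d,p}}^2\lesssim_{d,p}n^{1-2/p_0}\log n\sum_i\|\Lambda_i\|_{\mathcal L^n_{d,p}}^2,
\]
which is the claimed bound.\qed

\end{document}
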